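\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem*{Def}{Definition}
\newtheorem*{ThBi}{Theorem (Biebler \cite[Theorem B]{Bi})}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\newtheorem*{CoC}{Corollary C}
\newtheorem*{ThD}{Theorem D}
\newtheorem*{Question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ms}{m_{\mathrm s}}
\newcommand{\mun}{m_{\mathrm u}}
\newcommand{\Es}{E^{\mathrm s}}
\newcommand{\Eu}{E^{\mathrm u}}
\newcommand{\Wu}{W^{\mathrm u}_{\mathrm{loc}}}
\newcommand{\KK}{\overleftrightarrow{K}}
\newcommand{\inte}{\operatorname{int}}

\title{The sharp threshold for parablenders}
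\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A hyperbolic basic set of a $d$-parameter family of endomorphisms is a $C^s$-parablender when the $s$-jets of the points moving in its local unstable manifolds robustly fill an open set. Let $\Delta(p)$ be the zero of the pressure function of the stable Jacobian at the parameter $p$. We show that for a generic $C^r$-family, in any dimension, for every $1\le s\le r$ and every $p$, the basic set is a $C^s$-parablender at $p$ if and only if $\Delta(p)>\binom{d+s}{s}$. Above this threshold, and for $s<r$, almost every small polynomial perturbation of a fixed large degree is a parablender at every parameter. This strengthens a theorem of Biebler, which gives a set of jets of positive measure at almost every parameter, in the plane and under a stronger inequality. The proof constructs continuous densities on the space of jets, by means of multiple transversality and a square function estimate.
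\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Blenders, parablenders and almost parablenders}

The blenders of Bonatti and D\'iaz \cite{BD} are hyperbolic sets whose unstable set behaves robustly as an object of larger dimension than its leaves. Berger's parablenders \cite{Be} have this property at the level of jets with respect to parameters. They are the mechanism behind generic families with infinitely many sinks at every parameter. We ask: \emph{given a hyperbolic set, up to which order is it a parablender?}

Let $M$ be a smooth manifold of dimension $m$, properly embedded in some $\R^L$, and let $\pi$ be a smooth retraction onto $M$ of a neighborhood of $M$. For $M=\R^m$ we take $\pi=\mathrm{id}$. Let $\mathcal P\subset\R^d$ be compact, with $d\ge1$. A \emph{$C^r$-family} $F=(F_p)_p$ is a $C^r$-map $(p,x)\mapsto F_p(x)\in M$, defined for $x\in M$ and $p$ in a fixed neighborhood of $\mathcal P$. We use the topology of $C^r$-convergence on compact sets. We suppose that $F$ leaves invariant the continuation $K=(K_p)_p$ of a hyperbolic basic set, near which $F_p$ is a local diffeomorphism. Its stable and unstable dimensions $\ms,\mun\ge1$ are arbitrary. Basic sets are transitive and locally maximal, and local unstable manifolds have a fixed small size (see the Appendix).

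Let $\J^s_{p_0}\Wu(K)$ be the set of $s$-jets at $p_0$ of the $C^s$-maps $p\mapsto\zeta_p$ such that $\zeta_p$ lies in the continuation of one local unstable manifold of $K_{p_0}$. The space of all $s$-jets at $p_0$ has dimension $m\,\delta_{d,s}$, where
$$\delta_{d,s}:=\binom{d+s}{s}.$$

\begin{Def}[\cite{Be,BCP}]
Let $F$ be of class $C^{\max(1,s)}$. We say that $K$ is a {\bf $C^s$-parablender} at $p_0$ if some non-empty open set of $s$-jets is contained in $\J^s_{p_0}\Wu(\tilde K)$ for every family $\tilde F$ which is $C^{\max(1,s)}$-close to $F$. Here $\tilde K$ is the continuation of $K$.
\end{Def}

For $s=0$ this says that $K_{p_0}$ is a $C^1$-blender. The condition is open in the pair $(F,p_0)$, as one sees by translating the parameter near $p_0$. Hence being a $C^s$-parablender at every point of a compact set of parameters is an open condition on $F$.

Explicit parablenders were constructed in \cite{Be,BCP}. For an arbitrary basic set, Biebler obtained a measurable substitute, which he called an almost parablender. Let $\lambda_{\min}(p)$ be the minimum of $\|DF_p(\xi)\|$ over the unit stable vectors $\xi$ of $K_p$.

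\begin{ThBi}
Let $M=\R^2$, let $F$ be of class $C^r$ and let $s\le r-2$. Suppose that $h_{\mathrm{top}}(F_p|K_p)>\delta_{d,s}\,|\log\lambda_{\min}(p)|$ for all $p$. Then there is a finite-dimensional family of perturbations $(\Sigma_q)_q$ such that, for every $G$ which is $C^r$-close to $F$ and almost every $q$, the set $\J^s_p\Wu(\tilde K)$ associated to $G+\Sigma_q$ has positive Lebesgue measure for almost every $p$.
\end{ThBi}

Recently Berger and Biebler \cite{BB} produced true parablenders at almost every parameter in unfoldings of robust heterocycles. These are new hyperbolic sets, obtained by renormalization near a source. For blenders of diffeomorphisms, perturbation results under a dimension or entropy hypothesis are due to Moreira and Silva \cite{MS} and to Avila, Crovisier and Wilkinson \cite{ACW}. Both use the recurrent compact sets of Moreira and Yoccoz \cite{MY}.

\subsection{The threshold}

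For $x\in K_p$ put $\Jac_n(x):=|\det (D_xF_p^n|\Es_x)|$. Let $\Pi_p(\vartheta)$ be the topological pressure of the potential $\vartheta\log\Jac_1$ for $F_p|K_p$. The function $\Pi_p$ is strictly decreasing. Its unique zero $\Delta(p)$ depends continuously on $p$ and on $F$ in the $C^1$-topology, and
\begin{equation}\label{entropy}
\Delta(p)\ \ge\ \frac{h_{\mathrm{top}}(F_p|K_p)}{\ms\,|\log\lambda_{\min}(p)|}.
\end{equation}
Let $\mathrm{Pol}_D$ be the space of polynomial maps $\R^d\times\R^L\to\R^L$ of degree at most $D$. Our main result is the following.

\begin{ThA}
Let $F$ be a $C^1$-family and let $s\ge0$. Suppose that
$$(\star)\qquad \Delta(p)>\delta_{d,s}\qquad\forall p\in\mathcal P.$$
Then there are a $C^1$-neighborhood $\mathcal U$ of $F$ and, for each large $D$, an open neighborhood $\mathcal Q$ of $0$ in $\mathrm{Pol}_D$ with the following property. For every $G\in\mathcal U$ of class $C^{\max(2,s+1)}$, and for every $\Sigma$ in an open subset of full Lebesgue measure of $\mathcal Q$, the continuation of $K$ for the family $\pi\circ(G+\Sigma)$ is a $C^s$-parablender at every $p\in\mathcal P$.
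\end{ThA}

This is the finite-dimensional prevalence \cite{HK} used in \cite{Bi}, so by \eqref{entropy} Theorem A contains Biebler's theorem. Positive measure becomes robust interior, and almost every parameter becomes every parameter. The manifold and the stable dimension are arbitrary, and no conformality or domination is assumed inside $\Es$. Since the perturbations are polynomial, for $M=\R^m$ they preserve the classes of real analytic families and of polynomial families.

Condition $(\star)$ cannot be weakened.

\begin{ThB}
Let $F$ be of class $C^{\max(1,s)}$ and let $p_0\in\mathcal P$.
\begin{enumerate}
\item If $\Delta(p_0)<\delta_{d,s}$, then $\J^s_{p_0}\Wu(K)$ has zero Lebesgue measure.
\item If $s\ge1$ and $\Delta(p_0)\le\delta_{d,s}$, then $K$ is not a $C^s$-parablender at $p_0$.
\end{enumerate}
\end{ThB}

The second item fails for $s=0$, since a transitive Anosov diffeomorphism has $\Delta=1$. Together the two theorems describe generic families completely, including the order $s=r$ of Berger's original definition.

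\begin{CoC}
Let $1\le r\le\infty$, and let $\mathcal W$ be an open set of $C^r$-families on which the continuation of $K$ is defined.
\begin{enumerate}
\item Let $0\le s\le r$ be an integer. Among the families of $\mathcal W$ satisfying $(\star)$, those for which $K$ is a $C^s$-parablender at every $p\in\mathcal P$ form an open and dense set.
\item For a Baire generic family in $\mathcal W$, for every $p\in\mathcal P$ and every integer $1\le s\le r$,
$$K\text{ is a $C^s$-parablender at }p\iff\Delta(p)>\binom{d+s}{s}.$$
\end{enumerate}
\end{CoC}

Note that $\delta_{d,0}=1$ for all $d$. So, in the region $\Delta>1$, generic families with any number of parameters consist of blenders only. In this sense the exceptions have infinite codimension, as predicted by Berger's conjecture \cite[Conjecture A]{Bi}.

Theorem A uses one more derivative than the order of the jets. Proposition \ref{endpoint} shows that this cannot be avoided for $s=1$. We leave two points open.

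\begin{Question}
Does Theorem A fail for families $G$ of class $C^s$ also when $s\ge2$? What is the typical measure of $\J^s_p\Wu(K)$ when $\Delta(p)=\delta_{d,s}$?
\end{Question}

\section*{Words, jets and notations}

We fix $d,s$ and write $\delta=\delta_{d,s}$ and $N=\ms\delta$. Products of Euclidean spaces carry the maximum norm. Words $\alpha=a_1\cdots a_n$ in a finite alphabet $\A$ are read in the order of time.

An $s$-jet at $p$ of a map into a vector space $E$ is identified with its Taylor coefficients $x=(x_i)_{i\in\mathbb N^d,\,|i|\le s}\in\hat E:=E^\delta$. A $C^s$-map $g(p,x)$ induces, for each $p$, a map $\hat g$ which sends the jet of $x(\cdot)$ to the jet of $g(\cdot,x(\cdot))$. By the chain rule,
\begin{equation}\label{tri}
\hat g(x)_0=g(p,x_0),\qquad \hat g(x)_i=\partial_xg(p,x_0)\,x_i+g_i\big(p,(x_j)_{|j|<|i|}\big)\quad(i\neq0).
\end{equation}
Here $g_i$ is a polynomial in the $x_j$, $0<|j|<|i|$, whose coefficients are given by the derivatives of $g$ of order at most $|i|$ at $(p,x_0)$. If $g$ is $C^{s+1}$, then $\hat g$ is $C^1$ in $(p,x)$ and $D\hat g$ is block triangular, with $\delta$ diagonal blocks equal to $\partial_xg$. A function of a point is regarded as a function of a jet $x$ through $x_0$.

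\section{Example}

Let $F(x,y)=(x^2-6,\lambda(x)y)$, where $\lambda$ is smooth, equal to $1/2$ for $x\le-1$ and equal to $99/100$ for $x\ge1$. Let $K$ be the product of the Julia set of $x^2-6$ with $\{0\}$. It is a basic set of entropy $\log2$ with $\lambda_{\min}=1/2$. So the inequality of \cite{Bi} fails even for $s=0$. On the other hand $\Delta$ solves $2^{-\Delta}+0.99^\Delta=1$, whence $4<\Delta<5$.

Regard $F$ as a constant family with $d=1$. Almost every small polynomial perturbation of large degree is a $C^3$-parablender at every parameter. For every nearby smooth family and every parameter, the set of $4$-jets has zero measure.

Now take $\mathcal P=[-1,1]^2$ and $s=1$. Then $(\star)$ holds, because $\delta_{2,1}=3$. By Corollary C, parablenders at every parameter are $C^1$-open and dense near $F$. They are not prevalent among $C^1$-families:

\begin{Proposition}\label{endpoint}
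Let $(\Sigma_q)_q$ be a continuous finite-dimensional family of $C^1$-families with $\Sigma_0=0$. There are families $G$ arbitrarily $C^1$-close to $F$ such that, for every small $q$, the continuation of $K$ for $G+\Sigma_q$ fails to be a $C^1$-parablender at some $p\in\mathcal P$.
\end{Proposition}

\begin{proof}
We work with $z$ in a large disc of $\R^2$. Given $\epsilon>0$, let $Q'$ be a closed ball about $0$ on which $|\partial_p\Sigma_q|\le\epsilon$. We construct smooth families $\Gamma_n$, starting with $\Gamma_0=0$. At stage $n$ we have finitely many disjoint closed discs $P_\omega\subset\mathcal P$, compact sets $Q_\omega$ covering $Q'$ and smooth maps $\gamma_\omega$ such that
$$\partial_p\Gamma_n(p,z)=\gamma_\omega(z)\quad\text{and}\quad|\gamma_\omega(z)+\partial_p\Sigma_q(p,z)|\le2^{-n}\epsilon\qquad\text{for }(p,q)\in P_\omega\times Q_\omega.$$
Cover each $Q_\omega$ by small compact subsets $Q_{\omega'}$, and pick distinct points $p_{\omega'}\in\inte P_\omega$. Pick smooth maps $\gamma_{\omega'}$ with $|\gamma_{\omega'}+\partial_p\Sigma_q(p_{\omega'},\cdot)|<2^{-n-1}\epsilon$ for $q\in Q_{\omega'}$. Let $\chi$ be a bump function equal to $1$ near $0$, and put
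$$\Gamma_{n+1}=\Gamma_n+\sum_{\omega'}\chi\Big(\frac{p-p_{\omega'}}\eta\Big)\,(\gamma_{\omega'}-\gamma_\omega)(z)\cdot(p-p_{\omega'}).$$
For small $\eta$ the added term has $C^1$-norm $O(2^{-n}\epsilon)$. Small discs $P_{\omega'}$ about the points $p_{\omega'}$ complete the induction.

Let $G=F+\lim\Gamma_n$. For each $q\in Q'$, a nested sequence of discs gives a parameter $p$ with $\partial_p(G+\Sigma_q)(p,\cdot)=0$. At this parameter, the family acts on each of the two first order coefficients of a jet by its differential in $z$. By Lemma \ref{unstable}, a jet of $\J^1_p\Wu$ has a bounded backward orbit. So its two first order coefficients lie in the same unstable line. Such jets do not fill an open set.
\end{proof}

\section{Cross-map formalism and strategy}

\subsection{Systems of cross-maps}

We describe hyperbolic maps implicitly, as in \cite{PY}. Let $U\subset\R^{\mun}$ and $V\subset\R^{\ms}$ be the closed unit balls, and let $X=U\times V$. Let $P\subset\R^d$ be a closed ball and let $T$ be a closed ball about $0$ in $(\R^{\ms})^\A$. Write $\pr_a(t)=t^a$ for the components of $t\in T$. In Sections 3 to 5 we set $r:=\max(2,s+1)$.

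\begin{Def}
A {\bf system} is a collection of $C^r$-maps $(A_a,B_a)$, $a\in\A$, from a neighborhood of $P\times T\times X$ to $\R^{\mun}\times\R^{\ms}$, such that for each $(p,t)$ the maps $(u,v)\mapsto(A_a(u,v),v)$ and $(u,v)\mapsto(u,B_a(u,v))$ are embeddings of $X$. Their images are denoted by $R_a$ and $S_a$, and $f_a:R_a\to S_a$ is the diffeomorphism
$$f_a:(A_a(u,v),v)\mapsto(u,B_a(u,v)).$$
\end{Def}

We usually omit $(p,t)$. Given $0<\kappa<1\le b$, we consider three assumptions, required for all $a$ and at all points of $P\times T\times X$.

\medskip
\noindent{\bf(H)} \emph{Hyperbolicity.} The map $(A_a,B_a)$ sends $X$ into $\frac14X$, and its differential in $(u,v)$ has norm at most $1/10$.

\smallskip
\noindent{\bf(T)} \emph{Transversality.} $\|\partial_tA_a\|\le1/10$ and $\|(\partial_vB_a)^{-1}\partial_tB_a-\pr_a\|\le1/10$.

\smallskip
\noindent{\bf(F)} \emph{Fatness.} There is a probability vector $(w_a)$ such that $w_a|\det\partial_vB_a|^{-\delta}\le\kappa$. Moreover $\#\A$ and $\|Df_a^{\pm1}\|$ are at most $\Theta:=\kappa^{-b}$.

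\medskip
We now pass to jets, in the variable $t$ as well as in $(u,v)$. Let $\hat T$ be the set of jets $t$ with $t_0\in T$ and $|t_i|\le1$ for $i\ne0$. By {\bf(H)} and \eqref{tri}, we can choose successively $1=\ell_0\ll\ell_1\ll\dots\ll\ell_s$ so that the box
$$\hat X=\hat U\times\hat V:=\{x:\ |x_i|\le \ell_{|i|}\text{ for all }i\}$$
is sent into $\frac12\hat X$ by $(\hat A_a,\hat B_a)$, for all $a\in\A$, $p\in P$ and $t\in\hat T$. Put $\hat S_a=\{(u,\hat B_a(u,v)):(u,v)\in\hat X\}$. On this set we have the $C^1$-embedding
$$\hat f_a^{-1}:(u,\hat B_a(u,v))\mapsto(\hat A_a(u,v),v).$$
For $\alpha=a_1\cdots a_n$ let $f_\alpha=f_{a_n}\circ\dots\circ f_{a_1}$ and $w_\alpha=w_{a_1}\cdots w_{a_n}$. Let $S_\alpha$ and $\hat S_\alpha$ be the domains of $f_\alpha^{-1}$ and $\hat f_\alpha^{-1}$.

Let $Q$ be the set of polynomial maps $q:\R^d\to(\R^{\ms})^\A$ of degree at most $s$ such that $\J^s_pq\in\inte\hat T$ for all $p\in P$. It is a bounded open neighborhood of $0$. Substituting $t=q(p)$ gives a family of maps $f_a$ indexed by $p$ alone. Its action on jets at $p$ is $\hat f_a$, taken at $t=\J^s_pq$.

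\begin{Def}
The system has the {\bf covering property} at $(p,q)$ if there is a non-empty compact set $Y\subset\inte\hat X$ such that every $y\in Y$ satisfies $y\in\hat S_\alpha$ and $\hat f_\alpha^{-1}(y)\in\inte Y$ for some non-empty word $\alpha$.
\end{Def}

This is the criterion of \cite{MY,BCP}, written for jets of cross-maps. Theorem A rests on the following statement.

\begin{ThD}
There is $\kappa_0>0$, depending only on $\mun,\ms,d,s,b$, such that every system satisfying {\bf(H)}, {\bf(T)} and {\bf(F)} with $\kappa\le\kappa_0$ has, for almost every $q\in Q$, the covering property at $(p,q)$ for all $p\in P$.
\end{ThD}

\subsection{Strategy and organization}

We push a smooth density on the space of jets forward by the maps $\hat f_a$, with weights $w_a$. If the resulting densities $h_n$ converge \emph{uniformly}, to a limit independent of the initial density, then a superlevel set of the limit has the covering property.

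The classical transversality method \cite{SSU,Bi} moves two pieces relative to each other, and gives a density in $L^2$. Assumption {\bf(T)} lets us move $k$ pieces independently, for a large fixed $k$. We use this twice. First, a dichotomy borrowed from Bourgain and Guth \cite{BG} bounds $h_n$ in $L^k$. Second, the small scale oscillations of $k$ distinct pieces have a product of almost zero mean. As in the work of Gressman, Pierce, Roos and Yung \cite{GPRY}, this gives a square function estimate. From it we deduce a Lasota--Yorke inequality for a Besov seminorm based on $L^k$. Inequalities of this kind, based on $L^2$, are known for solenoidal attractors \cite{AGT,GPU}. Because $k$ is large, ours gives uniform control in all variables, including $p$.

Section \ref{prelim} contains two lemmas on compositions and jets. Theorem D is proved in Section \ref{dens}. In Section \ref{horse} we find a system inside any basic set satisfying $(\star)$, and prove Theorem A. Theorem B and Corollary C are proved in Section \ref{below}.

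\section{Compositions and jets at small scales}\label{prelim}

\begin{Lemma}\label{words}
For each non-empty word $\alpha$, the map $f_\alpha$ is given by a cross-map $(A_\alpha,B_\alpha)$ which satisfies {\bf(H)}. Moreover:
\begin{enumerate}
\item The maps $(A_\alpha,B_\alpha)$ are bounded in $C^r(P\times T\times X)$, uniformly in $\alpha$.
\item If $\alpha^1,\dots,\alpha^k$ have distinct last letters, the linear map $\dot t\mapsto(\partial_tB_{\alpha^j}\,\dot t)_{1\le j\le k}$ has a right inverse of norm at most $2\Theta$. The $k$ derivatives may be taken at different points.
\item The map $(\hat A_\alpha,\hat B_\alpha)$ sends $\hat X$ into $\frac12\hat X$. The oscillation of $\hat A_\alpha$ in $u$ and the oscillation of $\hat B_\alpha$ in $v$ are $O(4^{-|\alpha|})$.
\end{enumerate}
\end{Lemma}

\begin{proof}
An orbit $(u^j,v^j)_{0\le j\le n}$ following $\alpha=a_1\cdots a_n$, with $(u^n,v^0)=(u,v)$ given, is a solution of
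\begin{equation}\label{chain}
z^j:=(u^{j-1},v^j)=(A_{a_j},B_{a_j})(u^j,v^{j-1}),\qquad1\le j\le n.
\end{equation}
This is a fixed point equation for a $\frac1{10}$-contraction of $X^n$ whose $C^r$-norm is bounded independently of $\alpha$. We put $(A_\alpha,B_\alpha)=(u^0,v^n)$. This gives {\bf(H)} and item 1.

Differentiate \eqref{chain} along $\dot t$, with $|\dot t|\le1$. By {\bf(T)} we get $\max|\dot z^j|\le\frac1{10}\max|\dot z^j|+\frac{11}{100}$, so $\max|\dot z^j|\le\frac18$. With $a=a_n$ we have $\dot v^n=\partial_vB_a\,\dot v^{n-1}+\partial_tB_a\,\dot t$. Hence
$$\|(\partial_vB_a)^{-1}\partial_tB_\alpha-\pr_a\|\le\tfrac18+\tfrac1{10}<\tfrac14.$$
Restrict $\dot t$ to the components indexed by the $k$ last letters. Since $\|(\partial_vB_a)^{-1}\|\le\Theta$, item 2 follows.

The jets of orbits solve \eqref{chain} with hats. By \eqref{tri}, for small $\epsilon$ the maps $(\hat A_a,\hat B_a):\hat X\to\frac12\hat X$ are $\frac14$-Lipschitz for the norm $\max_i\epsilon^{|i|}|x_i|$. So the solution lies in $(\frac12\hat X)^n$. For two solutions with the same $v^0$, let $e_j$ be the distance between their terms $z^j$, let $e_0=0$, and let $e_{n+1}$ be the distance between their data $u^n$. Then $e_j\le\frac14\max(e_{j-1},e_{j+1})$, so $e_j\le e_{j+1}/4$ by induction. This gives item 3 for $\hat A_\alpha$. The case of $\hat B_\alpha$ is symmetric.
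\end{proof}

Under suitable dilations, the action on jets is asymptotically linear and diagonal. For $\rho>0$ and a jet $\xi$, put
$$\rho\odot\xi:=(\rho^{\,s+1-|i|}\xi_i)_i.$$
Linear maps act on jets coefficient by coefficient.

\begin{Lemma}\label{blow}
Let $g$ be $C^r$ near $x_0$, let $\rho$ be small, let $1\le R\le1/\rho$ and let $|\xi|\le R$. Then
$$\rho^{-1}\odot\big(\hat g(x+\rho\odot\xi)-\hat g(x)\big)=\partial_xg(p,x_0)\,\xi+O(\rho R^2),$$
provided $g$ is defined on the segment from $x_0$ to $x_0+\rho^{s+1}\xi_0$. The constant depends only on bounds for $|x|$ and $\|g\|_{C^r}$.
\end{Lemma}

\begin{proof}
For the coefficient $i=0$ this is Taylor's formula, since $r\ge2$. Let $i\ne0$. The coefficients of $x$ of order less than $|i|$ move by at most $\rho^{s+2-|i|}R$. In \eqref{tri}, both $\partial_xg$ and $g_i$ are Lipschitz functions of these coefficients, since $r\ge s+1$. After division by $\rho^{s+1-|i|}$, the error is $O(\rho R)$.
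\end{proof}

\section{Continuous densities: proof of Theorem D}\label{dens}

\subsection{Notations and first facts}

Put $\tau=1/(16b)$, $e=d+m\delta$ and $e'=(s+1)(m\delta+1)+1$. Fix an even integer $k\ge64\,b\,e\,e'$. Then
\begin{equation}\label{const}
\Theta^\tau=\kappa^{-1/16},\qquad\Theta^{3e/k}\le\kappa^{-1/16},\qquad ee'/k\le\tau/2.
\end{equation}
{\bf The letter $c$ denotes constants depending only on $\mun,\ms,d,s,b$.} The number $\kappa_0$ will be small in terms of these constants only. The letter $C$ denotes constants which may also depend on the system and on the auxiliary functions chosen below, but never on $n$, $\rho$ or $p$.

For fixed $p$, we write $\|\cdot\|_k$ for the $L^k$-norm in the jet variables $(t,y)$, where $y=(u,v)$. Functions are extended by zero outside their domains. In particular $g\circ\hat f_a^{-1}=0$ outside $\hat S_a$. The map $q\mapsto\J^s_pq$ is a linear isomorphism preserving volume. So a bound on $\|g\|_k$ which is uniform in $p$ gives a bound in $L^k(P\times Q\times\hat X)$.

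The Jacobian of $\hat f_a$ lies between $\Theta^{-m\delta}$ and $\Theta^{m\delta}$, and $\#\A\le\Theta$. Hence
\begin{equation}\label{max}
\big\|\max_a|g|\circ\hat f_a^{-1}\big\|_k\le\Theta^{e/k}\|g\|_k.
\end{equation}
The set $P\times\hat X$ is a convex body of dimension $e$. Averaging over balls shows that a Lipschitz function $g$ on it satisfies
\begin{equation}\label{interp}
\sup|g|\le C\epsilon^{-e/k}\|g\|_{L^k(P\times\hat X)}+\epsilon\,\mathrm{Lip}(g),\qquad0<\epsilon\le1.
\end{equation}

The maps $f_a$ do not preserve the vertical direction, so Jacobians along vertical planes are not multiplicative. We therefore also use differential forms. On $S_\alpha$, let $\nu_\alpha$ be the $v$-coordinate of $f_\alpha^{-1}$. Then $d\nu_\alpha=(\partial_vB_\alpha)^{-1}(dv-\partial_uB_\alpha\,du)$. Define on $S_\alpha$
$$j_\alpha=|\det\partial_vB_\alpha|^{-1},\qquad\Omega_\alpha=j_\alpha\bigwedge_{l=1}^{\ms}(dv-\partial_uB_\alpha\,du)_l.$$
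Up to the sign of $\det\partial_vB_\alpha$, the form $\Omega_\alpha$ is the pullback of the volume form by $\nu_\alpha$. For the empty word we take $B_\alpha(u,v)=v$.

\begin{Lemma}\label{cocycle}
For all words $\alpha,\beta$ we have $c^{-1}j_{\alpha\beta}\le j_\beta\cdot j_\alpha\circ f_\beta^{-1}\le c\,j_{\alpha\beta}$ on $S_{\alpha\beta}$. For a letter $a$ we have $\Omega_{\alpha a}=\pm(f_a^{-1})^*\Omega_\alpha$, with a sign depending only on $a$. The action of $Df_a^{-1}$ on $\ms$-forms has norm at most $c\,j_a$.
\end{Lemma}

\begin{proof}
Since $\nu_{\alpha\beta}=\nu_\alpha\circ f_\beta^{-1}$, we have
$$(\partial_vB_{\alpha\beta})^{-1}=(\partial_vB_\alpha)^{-1}(I-\partial_uB_\alpha\,\partial_vA_\beta)(\partial_vB_\beta)^{-1}.$$
The middle factor is $\frac1{100}$-close to $I$. This proves the first two assertions. Next, $Df_a^{-1}$ is the product of a matrix of norm at most $1$ with the inverse of the differential of $(u,v)\mapsto(u,B_a)$. This differential has norm at most $1$ and determinant $\pm1/j_a$. By Jacobi's formula, all minors of its inverse are at most $c\,j_a$ in modulus.
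\end{proof}

An \emph{initial datum} is a pair $(\beta,\phi)$, where $\beta$ is a word and $\phi$ is a smooth probability density with compact support in $\inte\hat V$. It defines $C^1$-functions of $(p,t,y)\in P\times\hat T\times\hat X$:
$$h_n=\sum_{\alpha\in\A^n}w_\alpha\,(\phi\circ\hat\nu_{\beta\alpha})\,j_{\beta\alpha}^{\,\delta},\qquad\omega_n=\sum_{\alpha\in\A^n}w_\alpha\,(\phi\circ\hat\nu_{\beta\alpha})\,\Omega_{\beta\alpha}^{\otimes\delta}.$$
The function $\omega_n$ takes values in the fixed space $(\bigwedge^{\ms}(\R^m)^*)^{\otimes\delta}$. One of its coordinates is $h_n$, and $|\omega_n|\le c\,h_n$.

Let $n\ge1$. Then $h_n$ and $\omega_n$ vanish unless $v\in\frac12\hat V$. We write $h_{n,a}$ and $\omega_{n,a}$ for the sums over the words $\alpha$ ending with $a$. Put $\kappa_a=w_aj_a^\delta\le\kappa$. By Lemma \ref{cocycle}, for all $n\ge0$,
\begin{equation}\label{rec}
c^{-1}h_{n+1,a}\le\kappa_a\cdot h_n\circ\hat f_a^{-1}\le c\,h_{n+1,a},\qquad\omega_{n+1,a}=\mathcal M_a\cdot\omega_n\circ\hat f_a^{-1}.
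\end{equation}
Here $\mathcal M_a$ is a matrix-valued $C^1$-function, independent of $n$, with $\|\mathcal M_a\|\le c\,\kappa_a$.

These functions are superpositions of graphs. For $W=(\alpha,v')\in\A^n\times\hat V$ put
$$\gamma_W(t,u)=\hat B_{\beta\alpha}(p,t,u,v').$$
Let $\mu$ be the product of $(w_\alpha)_\alpha$ with $\phi\,dv'$, and let $\mu_a$ be its restriction to the words ending with $a$. These measures do not depend on $(p,t,u)$. By change of variables:
\begin{equation}\label{graphs}
h_{n,a}(t,u,\cdot)\text{ is the density of the image of $\mu_a$ by }W\mapsto\gamma_W(t,u).
\end{equation}

\subsection{High moments}

\begin{Proposition}\label{Lk}
For every initial datum, $\|h_n\|_k\le C$.
\end{Proposition}

\begin{proof}
Let $a_1,\dots,a_k$ be distinct letters, and let $W^j$ have last letter $a_j$. Fix $u$ and consider the map $\Gamma:t\in\hat T\mapsto(\gamma_{W^j}(t,u))_{j\le k}$. Its coefficient of order $0$ depends only on $t_0$. By Lemma \ref{words}, it is a $C^2$-bounded submersion whose differential $\mathbf L(t_0)$ has a bounded right inverse. So it sends the Lebesgue measure on $T$ to a measure of density at most $C$. By \eqref{tri}, the coefficient $\Gamma(t)_i$ is $\mathbf L(t_0)t_i$ plus a function of the coefficients of $t$ of lower order. By Fubini's theorem, $\Gamma$ sends the Lebesgue measure on $\hat T$ to a measure of density at most $C$.

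Integrate this bound against $\mu_{a_1}\times\dots\times\mu_{a_k}$. By \eqref{graphs}, the function
$$(v^1,\dots,v^k)\mapsto\int_{\hat T}\prod_jh_{n,a_j}(t,u,v^j)\,dt$$
is at most $C$ almost everywhere. It is continuous, so the bound holds on the diagonal. Hence $\int\prod_jh_{n,a_j}\,dt\,dy\le C$.

Non-negative numbers $x_a$ satisfy
$$\sum_ax_a\le k\max_ax_a+\#\A\cdot\Big(\sum_{a_1,\dots,a_k\text{ distinct}}x_{a_1}\cdots x_{a_k}\Big)^{1/k},$$
as one sees by sorting them. Apply this to $x_a=h_{n+1,a}$. By \eqref{rec} and \eqref{max},
$$\|h_{n+1}\|_k\le c\,\kappa\,\Theta^{e/k}\|h_n\|_k+C.$$
By \eqref{const}, the factor $c\,\kappa\,\Theta^{e/k}$ is at most $1/2$ when $\kappa_0$ is small.
\end{proof}

We deduce the existence of a weight adapted to the overlaps of the sets $\hat S_a$. Fix a smooth function $0\le\zeta\le1$, equal to $1$ on $\frac23\hat X$ and supported in $\frac34\hat X$. For a function $g$ on $\hat X$ put
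$$\mathcal Lg=\sum_a\kappa_a\cdot(\zeta g)\circ\hat f_a^{-1}.$$

\begin{Lemma}\label{weight}
There are open sets $Q_l\subset Q$, $l\ge1$, whose union has full measure in $Q$, and for each $l$ a $C^1$-function $H\ge1$ on $P\times Q_l\times\hat X$, such that $\mathcal LH\le\kappa^{-1/2}H$.
\end{Lemma}

\begin{proof}
Take a datum with $\beta$ empty and $\phi>0$ on $\frac34\hat V$. By \eqref{rec}, $\mathcal L^l1\le Cc^lh_l$ for $l\ge1$.

The function $\mathcal L^l1$ is a sum of at most $\Theta^l$ products of $l$ factors bounded by $1$. By \eqref{tri}, we have $\|D\hat f_a^{-1}\|\le2\Theta$ for the norm $\max_i\epsilon^{|i|}|x_i|$ with small $\epsilon$. So, for fixed $q$, each factor is $C(3\Theta)^l$-Lipschitz in $(p,y)$. As $\Theta$ is large, $\mathrm{Lip}(\mathcal L^l1)\le C\Theta^{3l}$. Now \eqref{interp} with $\epsilon=\Theta^{-3l}$ and Proposition \ref{Lk} give
$$\Big\|\max_{P\times\hat X}\mathcal L^l1\Big\|_{L^k(Q)}\le C(c\,\Theta^{3e/k})^l\le C\kappa^{-l/4}$$
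when $\kappa_0$ is small. Let $Q_l$ be the open set of those $q$ for which this maximum is less than $\kappa^{-l/2}$. Then $\Leb(Q\setminus Q_l)\to0$. On $Q_l$ put $H=\sum_{j=0}^{l-1}\kappa^{j/2}\mathcal L^j1$. Then $\kappa^{1/2}\mathcal LH=H-1+\kappa^{l/2}\mathcal L^l1\le H$.
\end{proof}

Fix $l$, a smooth function $\eta\ge0$ with compact support in $Q_l$, and an initial datum. For $n\ge1$ put
$$\Xi=\eta(q)\,\zeta(y)\,H^{-1/2},\qquad g_n=\Xi\,\omega_n,\qquad g_{n,a}=\Xi\,\omega_{n,a}.$$
For each $p$, these are $C^1$-functions of $(t,y)$ supported in a fixed compact subset of $\inte(\hat T\times\hat X)$. By Proposition \ref{Lk}, $\|g_n\|_k\le C$.

\subsection{A square function estimate}

For a function $\psi$ on $(\R^m)^\delta$, put
$$\psi_\rho g(t,y)=\int\psi(\xi)\,g(t,y+\rho\odot\xi)\,d\xi.$$
We call $\psi$ a \emph{test function} if it is supported in $\{|\xi|\le2\}$, has zero integral and satisfies $\|\psi\|_{C^1}\le1$.

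\begin{Proposition}\label{square}
There is $\rho_0>0$ such that, for all $n\ge1$, all $\rho\le\rho_0$ and every test function $\psi$,
$$\|\psi_\rho g_n\|_k\le c\,\Big\|\Big(\sum_a|\psi_\rho g_{n,a}|^2\Big)^{1/2}\Big\|_k+C\rho^{1/3}.$$
\end{Proposition}

We need the following inequality for real numbers $x_a$ (compare \cite{GPRY}):
\begin{equation}\label{newton}
\Big(\sum_ax_a\Big)^k\le2\sum_{a_1,\dots,a_k\text{ distinct}}x_{a_1}\cdots x_{a_k}+c\Big(\sum_ax_a^2\Big)^{k/2}.
\end{equation}
To prove it, let $S_1=\sum x_a$ and $S_2=(\sum x_a^2)^{1/2}$. We have $|\sum x_a^i|\le S_2^i$ for $i\ge2$. So, by Newton's identities, the sum over distinct letters differs from $S_1^k$ by at most $c\sum_{j\le k-2}|S_1|^jS_2^{k-j}$. By Young's inequality this is at most $\frac12S_1^k+c\,S_2^k$, because $k$ is even.

\begin{proof}[Proof of Proposition \ref{square}]
It suffices to treat one coordinate of $g_n$, which we still denote by $g_n$. As in \eqref{graphs}, $g_{n,a}(t,u,\cdot)$ is the density of the image of $\theta_W(t,u)\,d\mu_a(W)$ by $W\mapsto\gamma_W(t,u)$. The amplitude $\theta_W$ is the product of $\Xi(t,u,\gamma_W)$ with a polynomial in the entries of $\partial_uB_{\beta\alpha}$. By Lemma \ref{words}, the functions $\theta_W$ and $\gamma_W$ are uniformly bounded and uniformly Lipschitz, also with respect to $p$.

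Put $R=\rho^{-1/3}$. Let $\sigma$ be a random vector in the space of the variable $t$, such that $\sigma/R$ has a fixed smooth density supported in the unit ball. Fix $(t,y)$, with $y=(u,v)$, and consider the random variables
$$x_a=\psi_\rho g_{n,a}(t+\rho\odot\sigma,y).$$
For small $\rho$, they vanish unless $(t,u)$ lies in a fixed compact subset of $\inte(\hat T\times\hat U)$. We assume that it does.

\medskip\noindent{\bf Step 1: Linearization.}
Let $\varrho$ be the determinant of $\xi\mapsto\rho\odot\xi$ on $\R^N=(\R^{\ms})^\delta$. Write $t'=t+\rho\odot\sigma$ and $u'=u+\rho\odot\xi$. Then
$$x_a=\varrho^{-1}\iint\theta_W(t',u')\,\psi\big(\xi,\rho^{-1}\odot(\gamma_W(t',u')-v)\big)\,d\xi\,d\mu_a(W).$$
Put $z_W=\rho^{-1}\odot(\gamma_W(t,u)-v)$. Let $L_W=\partial_tB_{\beta\alpha}$ and $L'_W=\partial_uB_{\beta\alpha}$, both taken at $(p,t_0,u_0,v'_0)$. By Lemma \ref{blow},
$$\rho^{-1}\odot(\gamma_W(t',u')-v)=z_W+L_W\sigma+L'_W\xi+O(\rho^{1/3}).$$
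Accordingly, define
$$\tilde x_a=\varrho^{-1}\int\theta_W(t,u)\,\Psi_W(z_W+L_W\sigma)\,d\mu_a(W),\qquad\Psi_W(z)=\int\psi(\xi,z+L_W'\xi)\,d\xi.$$
The functions $\Psi_W$ are uniformly bounded, are supported in $\{|z|\le4\}$ and have zero integral.

The integrands defining $x_a$ and $\tilde x_a$ differ by $O(\rho^{1/3})$. For small $\rho$, both vanish unless $|\xi|\le2$ and $|\rho^{-1}\odot(\gamma_W(t',u')-v)|\le3$. By \eqref{graphs},
\begin{equation}\label{err1}
|x_a-\tilde x_a|\le C\rho^{1/3}\int_{|\xi'|\le3}h_n(t+\rho\odot\sigma,\,y+\rho\odot\xi')\,d\xi'.
\end{equation}

\medskip\noindent{\bf Step 2: Products over distinct letters.}
Let $W^1,\dots,W^k$ have distinct last letters. By Lemma \ref{words}, the vector $(L_{W^j}\sigma)_j\in(\R^N)^k$ has a density $R^{-kN}\chi(\cdot/R)$ with $\|\chi\|_{C^k}\le C$. Thus
$$\mathbb E\prod_j\Psi_{W^j}(z_{W^j}+L_{W^j}\sigma)=R^{-kN}\int\prod_j\Psi_{W^j}(z^j)\ \chi\Big(\frac{(z^j-z_{W^j})_j}R\Big)\,dz^1\cdots dz^k.$$
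Expand the last factor at $z^1=\dots=z^k=0$ up to order $k-1$. Each monomial of degree less than $k$ is independent of one of the variables $z^j$, so it contributes zero. Hence the expectation is $O(R^{-kN-k})$. Moreover it vanishes unless $|z_{W^j}|\le CR$ for all $j$. For distinct letters $a_1,\dots,a_k$ we obtain
\begin{equation}\label{err2}
\Big|\mathbb E\prod_j\tilde x_{a_j}\Big|\le CR^{-k}\big(\varrho^{-1}R^{-N}\mu\{W:|z_W|\le CR\}\big)^k\le CR^{-k}\,\bar h(t,y)^k.
\end{equation}
Here $\bar h(t,y)$ is the mean value of $h_n(t,u,v+\rho\odot z)$ over $|z|\le CR$.

\medskip\noindent{\bf Step 3: Integration.}
By \eqref{newton} and \eqref{err2},
$$\mathbb E\Big(\sum_a\tilde x_a\Big)^k\le c\,\mathbb E\Big(\sum_a\tilde x_a^2\Big)^{k/2}+C\rho^{k/3}\,\bar h^k.$$
Integrate in $(t,y)$ and take $k$-th roots. Then replace $\tilde x_a$ by $x_a$, using \eqref{err1} and Minkowski's inequality. Both error terms are $C\rho^{1/3}$ times averages of translates of $h_n$. By Proposition \ref{Lk}, they contribute at most $C\rho^{1/3}$. In the two main terms, the translation by $\rho\odot\sigma$ disappears after integration in $t$.
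\end{proof}

\subsection{A Lasota--Yorke inequality}

Define the seminorm
$$[g]=\sup_{\rho>0,\ |\xi|\le1}\rho^{-\tau}\,\|g(t,y+\rho\odot\xi)-g(t,y)\|_k.$$
It is finite for compactly supported $C^1$-functions. Fix a smooth probability density $\varphi$ supported in $\{|\xi|\le1\}$. For $|\xi|\le1$, both $\varphi_{\rho/2}g-\varphi_\rho g$ and $\varphi_\rho g(t,y+\rho\odot\xi)-\varphi_\rho g(t,y)$ are of the form $c\,\psi_\rho g$ for a test function $\psi$. Moreover $g-\varphi_\rho g$ is the sum of the differences of the first kind over the scales $2^{-j}\rho$. Therefore
\begin{equation}\label{besov}
[g]\le c\sup_{\psi,\ \rho\le\rho_0}\rho^{-\tau}\|\psi_\rho g\|_k+2\rho_0^{-\tau}\|g\|_k.
\end{equation}
Conversely, $\|\psi_\rho g\|_k\le c\,\rho^\tau[g]$ for every test function.

\begin{Proposition}\label{LY}
We have $[g_{n+1}]\le\frac12[g_n]+C$ for $n\ge1$. In particular $[g_n]\le C$.
\end{Proposition}

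\begin{proof}
If $\omega_n(\hat f_a^{-1}y)\ne0$, then $\hat f_a^{-1}y$ lies in $\frac12\hat X$, where $\zeta=1$. So \eqref{rec} gives
$$g_{n+1,a}=\Phi_a\cdot g_n\circ\hat f_a^{-1},\qquad\Phi_a:=\zeta H^{-1/2}\,\mathcal M_a\cdot(\zeta H^{1/2})\circ\hat f_a^{-1}.$$
Over the support of $\eta$, the function $\Phi_a$ is $C^1$-bounded and is supported at a definite distance from $\partial\hat S_a$. By Lemma \ref{weight},
\begin{equation}\label{Phi}
\sum_a\|\Phi_a\|^2\le c\,\kappa\,\mathcal LH/H\le c\,\kappa^{1/2}.
\end{equation}

Let $\rho\le\rho_0$, reducing $\rho_0$ if necessary. Then $\psi_\rho g_{n+1,a}(y)$ vanishes unless $y+\rho\odot\xi\in\hat S_a$ for all $|\xi|\le2$. In that case write
$$\hat f_a^{-1}(y+\rho\odot\xi)=\hat f_a^{-1}(y)+\rho\odot\xi'.$$
The map $\xi\mapsto\xi'$ is injective and has Jacobian at least $\Theta^{-m\delta}$. By Lemma \ref{blow}, $|\xi'|\le2\Theta+C\rho\le3\Theta$. Put
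$$O_n(y)=\Big(\int_{|\xi'|\le3\Theta}|g_n(y+\rho\odot\xi')-g_n(y)|^k\,d\xi'\Big)^{1/k}.$$
Each $\rho\odot\xi'$ in this integral equals $(3\Theta\rho)\odot\xi''$ for some $|\xi''|\le1$. Hence
$$\|O_n\|_k\le c\,\Theta^{e/k+\tau}\rho^\tau[g_n].$$

In the integral defining $\psi_\rho g_{n+1,a}(y)$, replace $\Phi_a(y+\rho\odot\xi)$ by $\Phi_a(y)$. The error has $L^k$-norm at most $C\rho\|g_n\|_k\le C\rho$. Since $\psi$ has zero integral, we may then subtract $g_n(\hat f_a^{-1}y)$ under the integral. By H\"older's inequality and the change of variables $\xi\mapsto\xi'$, what remains is at most
$$c\,\Theta^{e/k}\,\|\Phi_a(y)\|\ O_n(\hat f_a^{-1}y).$$
Now \eqref{Phi}, \eqref{max} and \eqref{const} give
$$\Big\|\Big(\sum_a|\psi_\rho g_{n+1,a}|^2\Big)^{1/2}\Big\|_k\le c\,\kappa^{1/4}\,\Theta^{3e/k+\tau}\rho^\tau[g_n]+C\rho\le c\,\kappa^{1/8}\rho^\tau[g_n]+C\rho.$$
Since $\tau<1/3$, Proposition \ref{square} and \eqref{besov} yield $[g_{n+1}]\le c\,\kappa^{1/8}[g_n]+C$. We choose $\kappa_0$ so that $c\,\kappa_0^{1/8}\le1/2$.
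\end{proof}

\subsection{Proof of Theorem D}

\noindent{\bf Step 1: Uniform convergence.}
Let $\mathbb B$ be the Banach space $L^k\big(Q,C^0(P\times\hat X)\big)$. Write $\varphi_\rho g_n$ as an integral over the graphs $\gamma_W$, with amplitudes $\theta_W$. The kernel of $\varphi_\rho$ has $C^1$-norm at most $C\rho^{1-e'}$, and $\gamma_W,\theta_W$ are uniformly Lipschitz. So, for fixed $q$, the function $\varphi_\rho g_n$ is $C\rho^{1-e'}$-Lipschitz in $(p,y)$. Apply \eqref{interp} with $\epsilon=\rho^{e'}$. By Proposition \ref{LY} and \eqref{const},
$$\|\varphi_{\rho/2}g_n-\varphi_\rho g_n\|_{\mathbb B}\le C\rho^{\tau-ee'/k}+C\rho\le C\rho^{\tau/2}.$$
Sum over dyadic scales and keep one coordinate. Uniformly in $n$, we get
$$\|\Xi h_n-\varphi_\rho(\Xi h_n)\|_{\mathbb B}\le C\rho^{\tau/2}.$$

By item 3 of Lemma \ref{words}, the last $j$ letters of $W$ determine $\gamma_W$ up to $O(4^{-j})$. By \eqref{graphs}, for fixed $\rho$ the sequence $\varphi_\rho(\Xi h_n)$ therefore converges uniformly, to a limit independent of the initial datum. Hence $\Xi h_n$ converges in $\mathbb B$ to a limit independent of the datum.

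Take countably many functions $\eta$ such that the sets $\{\eta>0\}$ cover $\bigcup_lQ_l$. Take all the words $\beta$, and countably many densities $\phi$ such that each non-empty open subset of $\hat V$ contains the support of one of them. A diagonal extraction gives a subsequence of integers $n$ with the following property. For almost every $q\in Q$ there is a continuous function $h$ on $P\times\frac23\hat X$ such that, for each of these data, $h_n\to h$ uniformly on $P\times\frac23\hat X$ along the subsequence.

\medskip\noindent{\bf Step 2: The covering property.}
Fix such a $q$ and any $p\in P$. By \eqref{graphs}, Lemma \ref{cocycle} and a change of variables, for any datum and any $j\ge1$,
$$1=\int h_{n+j}(0,v)\,dv\le c\sum_{\alpha\in\A^j}w_\alpha\int_{\frac12\hat V}h_n(\hat A_\alpha(0,v),v)\,dv.$$
Let $n\to\infty$ along the subsequence. We find $\epsilon_0>0$, independent of $j$, a word $\beta\in\A^j$ and a point $v^*\in\frac12\hat V$ such that $h(\hat A_\beta(0,v^*),v^*)\ge2\epsilon_0$. Put
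$$Y=\{y\in\tfrac23\hat X:\ h(y)\ge\epsilon_0\}.$$
Take $j$ large. By item 3 of Lemma \ref{words} and the uniform continuity of $h$, there is an open neighborhood $V'$ of $v^*$ such that
$$Z:=\{(\hat A_\beta(u,v),v):\ u\in\hat U,\ v\in V'\}\subset\inte Y.$$
Now use the datum $(\beta,\phi)$, where $\phi$ belongs to our countable family and is supported in $V'$. For a large $n$ in the subsequence, $h_n>0$ on $Y$. So for each $y\in Y$ there is $\alpha\in\A^n$ with $y\in\hat S_{\beta\alpha}$ and $\hat\nu_{\beta\alpha}(y)\in V'$. Then $\hat f_{\beta\alpha}^{-1}(y)\in Z\subset\inte Y$. This proves Theorem D.\qed

\section{From basic sets to systems: proof of Theorem A}\label{horse}

Fix $p_*\in\mathcal P$. In Steps 1 to 3 we write $F_*=F_{p_*}$ and $K=K_{p_*}$, and $\KK$ is the space of full orbits in $K$. By $(\star)$, the number $\Pi:=\Pi_{p_*}(\delta)$ is positive.

\medskip\noindent{\bf Step 1: A horseshoe without early returns.}
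Each branch of the system must be perturbed at a place which no other branch visits. The second item below provides such places.

\begin{Lemma}\label{marker}
There are $\underline z\in\KK$ and $\varepsilon_0>0$ with the following property. For every neighborhood $\mathcal N$ of $\underline z$ there are arbitrarily large integers $\ell$ and $\ell$-periodic orbits $\underline x^a\in\mathcal N$, $a\in\A$, such that:
\begin{enumerate}
\item the points $x_0^a$ are $(\ell,\varepsilon_0)$-separated;
\item $\operatorname{dist}(x^a_j,z_0)>\varepsilon_0$ for $0<j<\ell$;
\item $\sum_a\Jac_\ell(x_0^a)^\delta\ge \exp(\ell\Pi/3)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By definition of the pressure, there are $\varepsilon'>0$ and, for arbitrarily large $n$, an $(n,2\varepsilon')$-separated set $\mathcal B\subset K$ with $\sum_{\mathcal B}\Jac_n^\delta\ge \exp(3n\Pi/4)$. Lift these orbit segments to $\KK$. By transitivity, we can complete each of them into a fine pseudo-orbit from a fixed base point to itself, by adding chains of bounded length at both ends. At the cost of a constant factor in the sum, we assume that the two added lengths are the same for all elements of $\mathcal B$. Let $n_0$ be the total length.

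Shadowing gives a continuous map $\iota:\mathcal B^{\mathbb Z}\to\KK$ which semi-conjugates the shift to the $n_0$-th iterate of the dynamics. If the pseudo-orbits are fine enough and $n$ is large, sequences with different $0$-th letters have $(n_0,\varepsilon')$-separated images. Moreover the numbers
$$J_x=\min\{\Jac_{n_0}(\iota(\mathfrak a)_0)^\delta:\ \mathfrak a_0=x\},\qquad x\in\mathcal B,$$
are at most $1$, and their sum is at least $1+\exp(n_0\Pi/2)$. Remove one letter from $\mathcal B$ to get $\mathcal B'$. Then $\sum_{\mathcal B'}J_x\ge \exp(n_0\Pi/2)$.

Let $K'\subset K$ be the compact invariant set formed by all the points of the orbits in $\iota(\mathcal B'^{\mathbb Z})$. Its entropy is at most $n_0^{-1}\log\#\mathcal B'$. The set $\{\iota(\mathfrak a)_0:\mathfrak a\in\mathcal B^{\mathbb Z}\}$ contains $(jn_0,\varepsilon')$-separated sets of cardinality $(\#\mathcal B)^j$ for all $j$. So it is not contained in $K'$. Choose $\underline z=\iota(\mathfrak a)$ with $z_0\notin K'$. By continuity we may assume that $\mathfrak a_i\in\mathcal B'$ for large $|i|$.

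Then $\operatorname{dist}(z_j,K')\to0$ as $|j|\to\infty$. In particular $z_0$ is not periodic, so $z_j\ne z_0$ for all $j\ne0$. Hence, for some $0<\varepsilon_0\le\varepsilon'$, the point $z_0$ is at distance greater than $2\varepsilon_0$ from $K'\cup\{z_j:j\ne0\}$.

Let $\A=(\mathcal B')^{n'}$. For $a\in\A$, let $\underline x^a$ be the image by $\iota$ of the periodic sequence with period
$$\mathfrak a_0\cdots\mathfrak a_{l-1}\ a\ \mathfrak a_{-l}\cdots\mathfrak a_{-1}.$$
Thus $\ell=(n'+2l)n_0$. For large $l$, uniformly in $n'$ and $a$, we have $\underline x^a\in\mathcal N$. Furthermore, for $0<j<\ell$, the point $x^a_j$ is $\varepsilon_0$-close to $z_j$ if $j\le ln_0/2$, to $z_{j-\ell}$ if $j\ge\ell-ln_0/2$, and to $K'$ otherwise. This gives item 2. Item 1 is clear, and item 3 holds when $n'$ is large compared with $l$.
\end{proof}

\noindent{\bf Step 2: The cross-maps.}
Identify $\Eu_{\underline z}$ and $\Es_{z_0}$ isometrically with $\R^{\mun}$ and $\R^{\ms}$, and use the chart $\Upsilon(u,v)=\exp_{z_0}(\varepsilon(u+v))$. We choose first $\varepsilon$ small, then $\mathcal N$ small, and then $\ell$ large.

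Consider the orbit segments of length $\ell$ which stay $O(\varepsilon)$-close to $\underline x^a$. They are determined by their final $u$-coordinate and their initial $v$-coordinate (see the Appendix). This defines a cross-map $(A_a,B_a)$ near $X$ for a branch $f_a$ of $\Upsilon^{-1}\circ F_*^\ell\circ\Upsilon$. The embedding conditions hold because $F_*$ is a diffeomorphism on small balls centered on $K$. The differential of $(A_a,B_a)$ is as small as we wish, and the periodic orbit gives a fixed point close to $0$. So {\bf(H)} holds with strict inequalities.

The preimages of a vertical plane along such a segment stay in a narrow cone around $\Es$. Hence
$$|\det\partial_vB_a|^\delta>\exp(-\ell\Pi/12)\,\Jac_\ell(x^a_0)^\delta.$$
Take $w_a$ proportional to $\Jac_\ell(x_0^a)^\delta$. By item 3 of Lemma \ref{marker},
$$w_a|\det\partial_vB_a|^{-\delta}<\kappa:=\exp(-\ell\Pi/4).$$
Both $\#\A$ and $\|Df_a^{\pm1}\|$ grow at most exponentially with $\ell$. So {\bf(F)} holds strictly, with $b$ independent of $\ell$. We fix $\ell$ so large that $\kappa\le\kappa_0$.

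\medskip\noindent{\bf Step 3: The unfolding.}
By items 1 and 2 of Lemma \ref{marker}, the set $\Upsilon(R_a)$ is disjoint from the sets $F_*^j(\Upsilon(R_{a'}))$ with $0\le j<\ell$ and $(j,a')\ne(0,a)$. Let $\chi_a$ be a smooth function on $\R^L$, equal to $1$ near the first set and to $0$ near the others. For an $\R^L$-valued family $G$ which is $C^1$-close to $F$, put
$$G_{p,t}(x)=\pi\Big(G_p(x)+\sum_a\chi_a(x)\,D_0(F_*\circ\Upsilon)(0,t^a)\Big).$$
The cross-maps persist for $G_{p,t}$. They are as smooth as $G$, and depend continuously on $G$ and on the $\chi_a$ in the $C^1$-topology.

Consider first $G=F$, $p=p_*$ and $t=0$. To first order in $t$, the perturbation precomposes $f_a$ with a map $x\mapsto x+Z(x)t^a$. The matrix $Z=(Z^{\mathrm u},Z^{\mathrm s})$ tends to $(0,I)$ as $\varepsilon\to0$, uniformly in $\ell$. Differentiating the relations defining the cross-map, we get
$$\partial_tB_a=\partial_vB_a\,Z^{\mathrm s}\,\pr_a,\qquad\partial_tA_a=(\partial_vA_a\,Z^{\mathrm s}-Z^{\mathrm u})\,\pr_a.$$
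So {\bf(T)} holds strictly.

All these inequalities are $C^1$-open. We may therefore replace the $\chi_a$ by polynomials which are $C^1$-close to them on a large ball. We then find a ball $P$ about $p_*$, a ball $T$, and a $C^1$-neighborhood $\mathcal U_*$ of $F$ among $\R^L$-valued families, with the following property. Every $G\in\mathcal U_*$ of class $C^{\max(2,s+1)}$ defines a system satisfying the assumptions of Theorem D. The set $Q$ does not depend on $G$. For $q\in Q$ we have
$$(G_{p,q(p)})_p=\pi\circ(G+\Sigma_q),$$
where $q\mapsto\Sigma_q$ is a linear map, independent of $G$, with values in some $\mathrm{Pol}_{D_*}$.

\medskip\noindent{\bf Step 4: Conclusion.}
We first check that the covering property at $(p,q)$ implies that $\pi\circ(G+\Sigma_q)$ has a $C^s$-parablender at $p$. By compactness, $Y$ is a finite union of compact sets $Y_\alpha\subset\inte\hat S_\alpha$ with $\hat f_\alpha^{-1}(Y_\alpha)\subset\inte Y$. By \eqref{tri}, a $C^{\max(1,s)}$-small perturbation of the family changes these finitely many inverse branches little in the $C^0$-topology. So the inclusions persist.

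Hence, for every nearby family, each $y\in Y$ has an infinite bounded backward orbit in the space of jets. The underlying orbit in $M$ stays $O(\varepsilon)$-close to a concatenation of the periodic orbits $\underline x^a$. By shadowing, it stays close to an orbit of the continuation $\tilde K$. By Lemma \ref{unstable}, $y\in\J^s_p\Wu(\tilde K)$. Thus $\inte Y$ is the required open set of jets.

Theorem D now shows that, for every $G\in\mathcal U_*$ of class $C^{\max(2,s+1)}$ and almost every $q\in Q$, the family $\pi\circ(G+\Sigma_q)$ has a $C^s$-parablender at every $p\in P$.

Let $D\ge D_*$. Take a neighborhood $\mathcal U$ of $F$, independent of $D$, and a ball $\mathcal Q$ about $0$ in $\mathrm{Pol}_D$, such that $\mathcal U+2\mathcal Q\subset\mathcal U_*$. Fix $G\in\mathcal U$ of class $C^{\max(2,s+1)}$. Let $\mathcal G$ be the open set of those $\Sigma\in\mathrm{Pol}_D$ for which $\pi\circ(G+\Sigma)$ has a $C^s$-parablender at every point of $P$. For each $\Sigma\in2\mathcal Q$ we have $\Sigma+\Sigma_q\in\mathcal G$ for almost every $q$. By Fubini's theorem, there is an arbitrarily small $q$ such that $\Sigma+\Sigma_q\in\mathcal G$ for almost every $\Sigma\in2\mathcal Q$. So $\mathcal G$ has full measure in $\mathcal Q$.

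Finally, cover $\mathcal P$ by finitely many balls $P$. Take the largest $D_*$, and intersect the neighborhoods $\mathcal U$ and $\mathcal Q$. This proves Theorem A.\qed

\section{Sharpness: proofs of Theorem B and Corollary C}\label{below}

Write $f=F_{p_0}$, $K=K_{p_0}$ and $\Pi=\Pi_{p_0}(\delta)$. Let $\hat F$ be the action of the family on $s$-jets at $p_0$. The size $|y|$ of a jet is measured in $\R^L$.

A \emph{branch of length $n$} at $x_0$ is a backward orbit $(x_0,\dots,x_{-n})$ of $f$ which satisfies estimate \eqref{conv} of the Appendix for some $\underline k\in\KK$ and all $j\le n$. The points which have a branch are close to $K$. We cover them by finitely many charts, in each of which some constant $\ms$-plane $E$ lies in a narrow stable cone. Fix one such chart and a large $R$. Let $\mathcal Y$ be the set of jets over this chart whose coefficients $y_i$, $i\ne0$, are within distance $R$ of $E$. Let $\mathcal N_n(y)$ be the number of branches of length $n$ at $y_0$ along which $|\hat F^{-n}(y)|\le R$.

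\begin{Lemma}\label{volume}
We have $\displaystyle\limsup_{n\to\infty}\frac1n\log\int_{\mathcal Y}\mathcal N_n\,d\Leb\le\Pi$.
\end{Lemma}

\begin{proof}
Fix $\eta>0$, and then a small $\varepsilon>0$. There are $(n+1,\varepsilon)$-spanning sets $\mathcal E_n\subset K$ with $\sum_{\mathcal E_n}\Jac_n^\delta\le C\exp(n(\Pi+\eta))$. Every branch follows some $z\in\mathcal E_n$, in the sense that
$$\operatorname{dist}(x_{-j},f^{n-j}(z))\le\varepsilon+\varepsilon_1\lambda^j,\qquad0\le j\le n.$$
Fix $z$. At each point $x_0$ at most one branch follows $z$, because $f$ is locally injective. Denote its endpoint by $g(x_0)$.

The preimages of $E$ along this branch stay in the stable cone. After a bounded number of steps they are as close to $\Es$ as we wish, provided $\varepsilon$ is small. So the Jacobian of $Dg$ on $E$ is at least $1/\Lambda$, where
$$\Lambda=C\exp(\eta n)\,\Jac_n(z).$$
The cone condition also applies to differences of nearby points. Hence $g$ sends each slice of its domain parallel to $E$ injectively into a uniformly Lipschitz graph over a bounded subset of $\Es_z$. So the domain of $g$ has measure at most $C\Lambda$.

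Now let $i\ne0$, and fix the coefficients of $y$ of order less than $|i|$. By \eqref{tri}, the $i$-th coefficient of $\hat F^{-n}(y)$ is $Dg(y_0)\,y_i$ plus a constant. Slicing again parallel to $E$, we see that the admissible $y_i$ form a set of measure at most $C\Lambda$. By Fubini's theorem, the branches following $z$ contribute at most $C\Lambda^\delta$ to the integral. It remains to sum over $z$ and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem B, item 1]
Consider a bounded part of $\J^s_{p_0}\Wu(K)$ over the chart. By Lemma \ref{unstable}, for large $R$ it is contained in $\mathcal Y\cap\{\mathcal N_n\ge1\}$ for all $n$. Since $\Pi<0$, it has zero measure by Lemma \ref{volume}.
\end{proof}

\begin{proof}[Proof of Theorem B, item 2]
Suppose that $K$ is a $C^s$-parablender at $p_0$, with $s\ge1$. Let $O$ be a robustly covered open set of jets, which we take bounded and over one chart. We show that $\Pi>0$. The idea is that robustness forces a definite loss of volume at each iteration.

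\medskip\noindent{\bf Step 1: Perturbations which do not change $f$.}
Let $i=(s,0,\dots,0)$. For a jet $y$ and a vector $\xi\in T_{y_0}M$, let $y+\xi$ be the jet obtained by adding $\xi$ to $y_i$. By \eqref{tri}, this does not depend on the chart, and $\hat F(y+\xi)=\hat F(y)+Df\,\xi$.

Let $Z$ be a smooth compactly supported vector field with $\sup|Z|\le\epsilon$. Let $\chi$ be a bump function equal to $1$ near $0$, and put
$$\tilde F_p(x)=F_p\circ\pi\Big(x+(p-p_0)^i\,\chi\Big(\frac{p-p_0}\eta\Big)Z(x)\Big).$$
As $\eta\to0$, all derivatives of order at most $s$ of the added term tend to $0$, except the pure $p$-derivatives of order $s$, which are $O(\epsilon)$. So, for $\eta$ small in terms of $Z$, the $C^s$-distance from $\tilde F$ to $F$ is at most $C\epsilon$, with $C$ independent of $Z$. Moreover $\tilde F_{p_0}=f$, and $\tilde F$ acts on jets by
$$\hat F_Z:y\mapsto\hat F(y+Z(y_0)).$$
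By the parablender property and Lemma \ref{unstable}, we can fix $\epsilon$ small and $R$ large so that $O\subset\mathcal Y$ and the following holds. \emph{For every such $Z$, every $y\in O$ and every $n$, there is a branch of length $n$ along which $y$ and all its $\hat F_Z$-preimages have size at most $R$.}

\medskip\noindent{\bf Step 2: The tree of branches.}
Fix $n$ and $y\in\mathcal Y$. The branches of length $n$ at $y_0$ form a finite tree with root $y_0$. If two vertices are the same point of $M$, then $y_0$ is periodic and its orbit stays near $K$. Such points are hyperbolic, so there are countably many of them, and we exclude them. The values of $Z$ at the vertices can then be prescribed independently.

For a vertex $z$, let $y^z$ and $E_z$ be the preimages of $y$ and $E$ at $z$, under the iterates of $\hat F$ and $Df$. Put $I_z=\{\xi\in E_z:|y^z+\xi|\le R\}$. For a compact set $\Gamma\subset E_z$, let $\Gamma^-$ be the set of centers of the closed $\epsilon$-balls of $E_z$ contained in $\Gamma$. Define $\Gamma_z=I_z$ at depth $n$, and at smaller depths
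$$\Gamma_z=I_z\cap\bigcup_{z'\text{ child of }z}Df(\Gamma_{z'}^-).$$

Suppose that $\xi\in E_z\setminus\Gamma_z$. We claim that $Z$ can be prescribed on the descendants of $z$, with norm at most $\epsilon$, so that along each path from $z$ to depth $n$, either $y^z+\xi$ or one of its $\hat F_Z$-preimages has size greater than $R$. This is clear if $\xi\notin I_z$. Otherwise, for each child $z'$ we have $Df^{-1}\xi\notin\Gamma_{z'}^-$. So we can choose $Z(z')\in E_{z'}$, of norm at most $\epsilon$, such that $\xi':=Df^{-1}\xi-Z(z')\notin\Gamma_{z'}$. The $\hat F_Z$-preimage of $y^z+\xi$ at $z'$ is $y^{z'}+\xi'$. The claim follows by induction.

Together with Step 1, the claim gives $O\cap(y+E)\subset y+\Gamma_{y_0}$.

\medskip\noindent{\bf Step 3: Loss of volume.}
Each $\Gamma_z$ has diameter at most $2R$. Any line which meets $\Gamma_z^-$ contains an interval of length $\epsilon$ of $\Gamma_z\setminus\Gamma_z^-$. Hence $\Leb(\Gamma_z^-)\le\theta\,\Leb(\Gamma_z)$, with $\theta=1-\epsilon/(2R)<1$. By induction,
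$$\Leb_E(\Gamma_{y_0})\le\theta^n\sum_{z\text{ of depth }n}\Leb_E(Df^n(I_z))=\theta^n\int_E\mathcal N_n(y+\xi)\,d\xi.$$
Integrating over the affine spaces $y+E$, we get $0<\Leb(O)\le\theta^n\int_{\mathcal Y}\mathcal N_n\,d\Leb$ for all $n$. By Lemma \ref{volume}, $\Pi\ge-\log\theta>0$. Thus $\Delta(p_0)>\delta$.
\end{proof}

\begin{proof}[Proof of Corollary C]
Openness in item 1 was noted after the definition of parablenders. For density, approximate a family satisfying $(\star)$ by a smooth one, which still satisfies $(\star)$, and apply Theorem A.

For item 2, let $B$ be the intersection of $\mathcal P$ with a closed ball of rational center and radius. Let $\mathcal W_{B,s}$ be the open set of families with $\Delta>\delta_{d,s}$ on $B$. By item 1 applied to $B$, the families of $\mathcal W_{B,s}$ which fail to have a $C^s$-parablender at some point of $B$ form a nowhere dense set. Remove these countably many sets from $\mathcal W$. Consider a remaining family with $\Delta(p)>\delta_{d,s}$. By continuity of $\Delta$, it belongs to $\mathcal W_{B,s}$ for some $B\ni p$. So it has a $C^s$-parablender at $p$. The converse is Theorem B.
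\end{proof}

\section{Appendix: hyperbolic sets of endomorphisms}

We collect the classical facts used above; see \cite{Pr,Ru,QZ}. Let $K=f(K)$ be a compact set near which $f$ is a $C^1$ local diffeomorphism. Let $\KK$ be the space of full orbits $\underline k=(k_j)_{j\in\mathbb Z}$ in $K$. The set $K$ is \emph{hyperbolic} if there is an invariant splitting $T_{k_0}M=\Eu_{\underline k}\oplus\Es_{k_0}$ over $\KK$ into a uniformly expanded and a uniformly contracted bundle. It is \emph{basic} if moreover it is transitive and \emph{locally maximal}: every full orbit which stays close enough to $K$ lies in $K$. Local maximality amounts to the local product structure which is also used in \cite{Bi}.

For a basic set, the shift on $\KK$ is transitive, expansive and has the shadowing property. It persists up to conjugacy under $C^1$-small perturbations, and $\Es$ varies continuously. This gives the continuity of $\Pi_p(\vartheta)$ and $\Delta(p)$.

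Fix $\underline k$, and use exponential charts at the points $k_j$, with adapted norms. On small balls, $f$ and the maps $G_p$ which are $C^1$-close to it are $C^1$-close to block diagonal hyperbolic linear maps $(L^{\mathrm u}_j,L^{\mathrm s}_j)$. So the relation $G_p(u^{j-1},v^{j-1})=(u^j,v^j)$ can be written
$$(u^{j-1},v^j)=\mathcal C_j(p,u^j,v^{j-1}).$$
Here $\mathcal C_j$ is a uniform contraction, as smooth as $G$, and $C^1$-close to $((L^{\mathrm u}_j)^{-1},L^{\mathrm s}_j)$.

On a time interval $[0,\ell]$, with $u^\ell$ and $v^0$ given, these equations have a unique small solution. Its differential is close, uniformly in $\ell$, to that of the linear problem, for which $(u^0,v^\ell)=(Df^{-\ell}u^\ell,Df^\ell v^0)$. The charts at the two ends may be replaced by $C^1$-close ones. This gives the cross-maps of Section \ref{horse}.

On the time interval $(-\infty,0]$, with $u=u^0$ given, the solutions are the backward orbits of the points of the local unstable manifold of $\underline k$. This is Irwin's construction \cite{Ir}. For the map $f$, these backward orbits satisfy
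\begin{equation}\label{conv}
\operatorname{dist}(x_{-j},k_{-j})\le\varepsilon_1\lambda^j,\qquad j\ge0,
\end{equation}
where $\lambda<1$, and $\varepsilon_1$ is small with the size of the local unstable manifolds. The next lemma is the usual link between jets and unstable manifolds; compare \cite[Section 5]{BCP}.

\begin{Lemma}\label{unstable}
Let $G$ be a $C^{\max(1,s)}$-family with a basic set $(K_p)_p$, and let $\hat G$ be its action on $s$-jets at $p_0$.
\begin{enumerate}
\item Every $y\in\J^s_{p_0}\Wu(K)$ has a bounded backward $\hat G$-orbit whose underlying orbit satisfies \eqref{conv} for some orbit $\underline k$ in $K_{p_0}$. For fixed $G_{p_0}$, the bound depends only on bounds for $|y|$ and for the $C^s$-norm of $G$ near $K$.
\item If $y$ has a bounded backward $\hat G$-orbit whose underlying orbit stays close enough to an orbit in $K_{p_0}$, then $y\in\J^s_{p_0}\Wu(K)$. The required closeness is uniform for $G$ in a $C^1$-neighborhood of a given family.
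\end{enumerate}
\end{Lemma}

\begin{proof}
The equations on $(-\infty,0]$ define a uniform contraction $\mathcal T_{p,u}$ of a ball in the space of bounded sequences. The derivatives of the maps $\mathcal C_j$ are bounded and equicontinuous. So $\mathcal T$ is of class $C^s$ in all its variables. Its fixed point is therefore a $C^s$-function of $(p,u)$ with values in the bounded sequences, and its derivatives are controlled by those of $G$. This gives item 1.

For item 2, represent the jets of the backward orbit by their Taylor polynomials in the charts. We obtain a polynomial $u(p)$ and a polynomial map $\mathbf z(p)$ into the bounded sequences. By Taylor's formula,
$$\|\mathcal T_{p,u(p)}(\mathbf z(p))-\mathbf z(p)\|_\infty=o(|p-p_0|^s).$$
Hence the fixed point of $\mathcal T_{p,u(p)}$ is $\mathbf z(p)+o(|p-p_0|^s)$. So the point of the local unstable manifold with unstable coordinate $u(p)$ has jet $y$ at $p_0$.
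\end{proof}

\end{document}
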